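\documentclass[12pt]{amsart}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,mathrsfs}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\EE}{\mathbb{E}_n}
\newcommand{\Pn}{\mathscr{P}_n}
\newcommand{\NN}{\mathscr{N}}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\MT}{\mathsf{MT}}
\newcommand{\Err}{\mathsf{Err}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\spc}{\operatorname{sp}}
\newcommand{\x}{\bm{x}}
\newcommand{\y}{\bm{y}}
\newcommand{\z}{\bm{z}}
\newcommand{\e}{{\bm{\epsilon}}}

\begin{document}
\title{Zeta ratios near the critical line}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study quadratic $L$-function ratios over $\FF_q(t)$ with $K$ numerators, $Q$ denominators and conductor of odd degree $n$. For fixed $q>2^{68(K+1)}$, we prove the asymptotic of the Ratios Conjecture at distance $\gg n^{-1/Q}$ from the critical line. For every odd $q$ and $Q\ge3$, it fails at distance $n^{-2/Q}/(4\log n)$ for infinitely many $n$, so the conjecture is false in its usual range. For $q$ as above, removing a sparse set of characters restores the asymptotic down to distance $O((\log n)/n)$.
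\end{abstract}

\maketitle

\section{Introduction}

The Ratios Conjecture of \cite{CFZ}, adapted to function fields in \cite{AK}, predicts the mean of a product of $K$ $L$-functions divided by $Q$ others. For quadratic characters over $\FF_q(t)$ with conductor of degree $n$, the denominators are allowed to lie at any distance $\beta\gg1/n$ from the critical line \cite[Conjecture~1.2]{BFK}. Progress has been of two kinds:
\begin{itemize}
\item analytic methods reach $\beta\gg n^{-1/(2Q)+\varepsilon}$ for $K=Q\le3$ \cite{BFK}, and $\beta\gg n^{-1/Q+\varepsilon}$ for $K=0$ with equal shifts \cite{Flo};
\item homological stability \cite{BDPW,MPPRW} was shown by Wang \cite[Theorem~1.1]{Wan} to cover all $K,Q$ for large $q$, at a distance $\beta>q^{-\delta}$ that does not shrink with $n$.
\end{itemize}
In this note we take all $K,Q$ to distance $n^{-1/Q}$, and show that the exponent cannot be raised beyond $2/Q$.

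Let $q$ be an odd prime power and $n=2g+1$. Write $\EE$ for the average over the set $\Pn$ of monic square-free $f\in\FF_q[t]$ of degree $n$. Let $\chi_f(r)=(\frac fr)$ for monic $r$.\footnote{The symbol $(\frac rf)$ of \cite{Wan} gives the same averages. By reciprocity it at most changes the sign of $q^{-s}$, and the permutation $f(t)\mapsto a^{-n}f(at)$ of $\Pn$, with $a$ a non-square, changes that sign too.}
For $\bm s\in\mathbb C^{K+Q}$, put
\[
\Phi_f=\frac{L(s_1,\chi_f)\cdots L(s_K,\chi_f)}{L(s_{K+1},\chi_f)\cdots L(s_{K+Q},\chi_f)},
\qquad \Err=\EE\Phi_f-\MT,
\]
where $\MT$ is the conjectured main term, recalled in \eqref{MT}. Fix $0<\varepsilon\le\frac18$, and let $\Reg(\beta)$ be the region
\[
\tfrac12\le\Re s_1,\dots,\Re s_K\le\tfrac34-\varepsilon,\qquad
\Re s_{K+1},\dots,\Re s_{K+Q}\ge\tfrac12+\beta.
\]
Numerators to the left of $\frac12$ reduce to these, since $\Phi_f$ and $\MT$ obey the same functional equations. We measure errors against the size of $\EE|\Phi_f|$ predicted by a random Euler product:
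\begin{equation}\label{S}
S=\exp\sum_{d\le n}\frac{h_d^2+h_{2d}}{2d},\qquad
h_d=\Re\Bigl(\sum_{i\le K}q^{d(1/2-s_i)}-\sum_{i>K}q^{d(1/2-s_i)}\Bigr).
\end{equation}
Note that $n^{-O(1)}\ll S\ll n^{O(1)}$. Implied constants, and constants $C$ (which may change from line to line), depend only on $q,K,Q$ and the other fixed parameters.

\begin{theorem}\label{main}
Fix $K\ge0$, $Q\ge1$, $c>0$, and an odd $q>2^{68(K+1)}$. Choose $\gamma,\omega>0$ with
\begin{equation}\label{cond}
2^{K+1}(1-q^{-\gamma})^{-Q}<q^{1/68-\omega}.
\end{equation}
Then for $\beta\ge cn^{-1/Q}$ and $\bm s\in\Reg(\beta)$,
\[
\EE\Phi_f=\MT+O\bigl(S\,q^{-\omega n\min(1,\,\beta/\gamma)}\bigr).
\]
If $K=0$, this holds for every odd $q$, with $\omega=\frac13$ and some $\gamma=\gamma(q,Q)$.
\end{theorem}

For $Q\ge2$ the error is smaller than every power of $n$. For $Q=1$ the estimate covers the whole conjectured range $\beta\gg 1/n$, and the error is $o(S)$ as soon as $\beta n\to\infty$. The restriction on $q$ does not involve $Q$.

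Up to the implied constant, Theorem~\ref{main} contains \cite[Theorem~1.1]{Wan} for $Q\ge1$. There $\delta=1/(2016(K+Q))$ and $q\ge2^{12+1/\delta}$, so \eqref{cond} holds with $\gamma=q^{-\delta}$ and some $\omega>\frac1{84}+K\delta$. This is so even though we use the stability slope $\frac1{34}$ of the current version of \cite{MPPRW}, rather than the slope $\frac1{12}$ quoted in \cite{Wan}.

\begin{corollary}\label{cor}
For every odd $q$ there is $\eta>0$ such that, for real $\beta\in[1/n,1]$,
\[
\EE\,L(\tfrac12+\beta,\chi_f)^{-1}=1+O(q^{-\eta\beta n}).
\]
\end{corollary}

An asymptotic for this mean at $\beta\asymp1/n$ is posed as an open problem in \cite[\S1]{Wan}. The corollary misses that scale only by a factor tending to infinity arbitrarily slowly.

It is natural to want the range $\beta\gg1/n$ for every $Q$. That statement is false.

\begin{theorem}\label{false}
Fix any odd $q$ and $K\ge0$. Let $n=q^k$ with $k$ even and large, and let $s_1=\dots=s_K=\frac58$.
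\begin{enumerate}
\item Let $Q\ge3$ and $s_{K+1}=\dots=s_{K+Q}=\frac12+\beta$, where $1/n\le\beta\le n^{-2/Q}/(4\log n)$. Then $\EE\Phi_f\ge2^{n/(2k)}$, whereas $\MT\ll n^{O(1)}$.
\item Let $Q=2$ and $\beta\ge1/(4n\log n)$. Then $|\Err|\ge\exp(-C\beta n^2)$ somewhere in $\Reg(\beta)$.
\end{enumerate}
\end{theorem}

Part (1) disproves \cite[Conjecture~1.2]{BFK} for three or more denominators. By part (2), for two denominators no fixed power saving, such as a square-root error, holds on $\Reg(c/n)$ for all $c>0$.

The failure in (1) is due to rare characters, and the conjecture can be repaired by discarding them.

\begin{theorem}\label{trim}
Let $q,K,Q$ be as in either case of Theorem~\ref{main}. There is $\eta>0$ with the following property. For $1/n\le\beta\le1$, let $\mathscr E$ be the set of $f\in\Pn$ such that $|L(s,\chi_f)|<q^{-\eta\beta n}$ for some $s$ with $\Re s\ge\frac12+\frac\beta2$. Then $|\mathscr E|\ll n^{C}q^{-\eta\beta n}|\Pn|$, and on $\Reg(\beta)$,
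\[
\EE[\Phi_f\bm1_{f\notin\mathscr E}]=\MT+O(n^{C}q^{-\eta\beta n/4}).
\]
\end{theorem}

The main analytic input is an upper bound with no $\varepsilon$ in its range and no logarithmic loss.

\begin{theorem}\label{upper}
Fix any odd $q$, integers $K,Q\ge0$, and $c>0$. If $\Re s_i\ge\frac12$ for $i\le K$ and $\Re s_i\ge\frac12+cn^{-1/Q}$ for $i>K$, then $\EE|\Phi_f|\ll S$.
\end{theorem}

For integral negative moments, this sharpens \cite[Theorem~1.3]{BFK} and the polynomial bounds of \cite[Theorem~1.2]{Flo}. For the Riemann zeta function, conditional sharp bounds at distance $1/\log T$ were recently obtained for negative moments of order less than one \cite{BFH}.

The proof of Theorem~\ref{upper} follows the scheme of \cite{Sou,Har,RS}, which was brought to negative moments in \cite{BFK}. Deducing ratio asymptotics from such bounds is also the strategy of \cite{BFK}. The idea of doubling the range with the quadratic large sieve is Florea's \cite{Flo}. We add a large sieve for powers of prime sums that loses only a constant per factor (Lemmas~\ref{sieve} and~\ref{twist}), and we treat the highest frequencies separately to reach the endpoint.

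Several questions remain open. For $Q\ge2$ we do not locate the critical exponent inside $[1/Q,2/Q]$. For fixed $q$ we do not get an error $o(S)$ at $\beta\asymp1/n$, nor a power saving that is uniform as $\beta\to0$. For $K\ge1$ we need $q$ large, which \cite{BFK} does not for $K=Q\le3$.

After setting up notation in \S\ref{frame}, we treat $\Reg(\gamma)$ in \S\ref{stable} and prove Theorem~\ref{upper} in \S\S\ref{LS}--\ref{UB}. The other results are deduced in \S\ref{proofs}. We assume throughout that $n$ is large, as we may.

\section{General framework}\label{frame}

Use the coordinates $x_i=q^{1/2-s_i}$ and $y_j=q^{1/2-s_{K+j}}$. By Weil's theorem, $L(s,\chi_f)=\Lambda_f(q^{1/2-s})$, where $\Lambda_f(x)=\det(1-x\Theta_f)$ and $\Theta_f\in\operatorname{USp}(2g)$. The letter $P$ denotes a monic prime, and $|P|=q^{\deg P}$. Put
\[
Z(\x,\y)=\frac{\prod_{i,j}(1-x_iy_j)}{\prod_{i\le i'}(1-x_ix_{i'})\prod_{j<j'}(1-y_jy_{j'})},
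\]
and define $A$ near the origin by
\[
ZA=\prod_P\biggl(\frac1{|P|+1}+\frac{|P|}{2(|P|+1)}\sum_{\pm}
\frac{\prod_j(1\pm y_j^{\deg P}|P|^{-1/2})}{\prod_i(1\pm x_i^{\deg P}|P|^{-1/2})}\biggr).
\]
The Euler product of $A$ converges absolutely when all variables have modulus less than $q^{1/4}$. The main term of \cite{CFZ,AK} is
\begin{equation}\label{MT}
\MT=\mathcal M[A],\qquad
\mathcal M[G]=\sum_{\e\in\{\pm1\}^K}Z(\x^\e,\y)\,G(\x^\e,\y)\prod_ix_i^{g(1-\epsilon_i)},
\end{equation}
where $\x^\e=(x_i^{\epsilon_i})_i$. It is holomorphic for $q^{-1/4}<|x_i|<q^{1/4}$ and $|y_j|<1$. Indeed, $\MT\prod x_i^{-g}$ is a holomorphic function anti-invariant under signed permutations, divided by the Weyl denominator of $\operatorname{Sp}(2K)$.

For monic $r$, the sum of $\chi_f(r)u^{\deg f}$ over monic square-free $f$ equals
\[
(1-qu^2)\prod_{P\mid r}(1-u^{2\deg P})^{-1}\sum_{h\text{ monic}}\Bigl(\frac hr\Bigr)u^{\deg h}.
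\]
The last sum is a polynomial of degree less than $\deg r$ unless $r$ is a square. Integrating over $|u|=q^{-1/2}$ gives $\EE\chi_f(r)=\bm1_{r=\square}\prod_{P\mid r}(1+|P|^{-1})^{-1}+O(C^{\deg r}q^{-n/2})$. Hence
\begin{equation}\label{origin}
\EE\Phi_f=ZA+O(q^{-n/2})\quad\text{on a fixed neighborhood of }(\x,\y)=0.
\end{equation}

If two points of the closed unit polydisc are within $\delta$ of each other, their coefficients $h_d$ differ by $O(\min(1,d\delta))$. Therefore
\begin{equation}\label{slow}
S(\x',\y')\ll(1+n\delta)^CS(\x,\y).
\end{equation}

To avoid the poles of the summands of \eqref{MT}, put $\x(z)=(x_le^{lz})_{l\le K}$. Each function $1-x_l(z)^{\epsilon_l}x_{l'}(z)^{\epsilon_{l'}}$ has the shape $1-ae^{bz}$ with $b$ a bounded nonzero integer. So there is a circle $|z|=r$, with $1/n\le r\le2/n$, on which all of them are $\gg1/n$. We call the points $\x(z)$ on this circle the \emph{perturbations} of $\x$. By the maximum principle, to bound $\MT$ or $\Err$ at $\x$ it is enough to bound it at the perturbations.

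\begin{lemma}[Size of the main term]\label{size}
We have $\MT\ll S$ on $\Reg(c/n)$, and $\MT\ll n^{C}$ on $\Reg(n^{-2})$.
\end{lemma}

\begin{proof}
The second bound is clear at the perturbations. For the first, let $Z^\flat$ be $|Z|$ with each factor $|1-u|$ replaced by $n^{-1}+|1-u|$. For $|u|\le1$ we have $\log(n^{-1}+|1-u|)=-\Re\sum_{d\le n}u^d/d+O(1)$. Thus on the closed unit polydisc, with $z_d=\sum x_i^d-\sum y_j^d$,
\[
Z^\flat\ll\exp\Re\sum_{d\le n}\frac{z_d^2+z_{2d}}{2d}\le S.
\]
Given $\e$, let $\x'$ be $\x$ with the coordinates having $\epsilon_i=-1$ conjugated, and let $\delta=\sum_{\epsilon_i=-1}(1-|x_i|)$. Then $S(\x',\y)=S(\x,\y)$, and $\x(z)^\e$ is within $O(\delta+1/n)$ of $\x'$. Hence $|Z(\x(z)^\e,\y)|\ll Z^\flat(\x(z)^\e,\y)\ll(1+n\delta)^CS$. The monomial in \eqref{MT} is $O(e^{-2g\delta})$, and $A$ is bounded.
\end{proof}

\section{Stable analysis}\label{stable}

Here we bound $\Err$ on $\Reg(\gamma)$. The method is that of \cite{BDPW,Wan}, shortened by a character identity and by telescoping in $g$.

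Let $\spc_\lambda$ be the irreducible character of $\operatorname{Sp}(2g)$ attached to a partition $\lambda$, taken to be zero if $\lambda$ has more than $g$ parts. Let $s_\lambda$ be the Schur function, and put $t_\lambda(g)=\EE\spc_\lambda(\Theta_f)$. We use the following known facts; see \cite[\S\S3 and~4.1]{Wan} for (1), (2) and the equivariance in (3).
\begin{enumerate}
\item By Grothendieck and Deligne, $(1-q^{-1})t_\lambda(g)$ is the alternating trace of Frobenius on the homology groups $H_k(g,\lambda)$ of the space of monic square-free polynomials of degree $n$, with coefficients in the local system attached to $\lambda$. The eigenvalues on $H_k$ have modulus at most $q^{-k/2}$.
\item $\sum_k\dim H_k(g,\lambda)\le2^n\spc_\lambda(1)$ \cite[Lemma~11.3.13]{BDPW}.
\item There are Frobenius-equivariant maps $H_k(g,\lambda)\to H_k(g+1,\lambda)$ \cite{BDPW}. They are isomorphisms for all $\lambda$ when $k\le(n-35)/34$ \cite[Proposition~1.5]{MPPRW}.
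\end{enumerate}
In both genera the local system has rank at most $s_\lambda(1^{n+1})$. Consequently
\begin{equation}\label{step}
|t_\lambda(g+1)-t_\lambda(g)|\ll(2q^{-1/68})^ns_\lambda(1^{n+1}).
\end{equation}

Define polynomials $s_\lambda(\y/\x)$ by the Cauchy identity
\begin{equation}\label{cauchy}
\sum_\lambda s_\lambda(\y/\x)s_\lambda(\z)=\prod_a\frac{\prod_i(1-x_iz_a)}{\prod_j(1-y_jz_a)}.
\end{equation}
These are the hook Schur functions, and they have nonnegative coefficients in $\y$ and $-\x$. Put $G_g=\sum_\lambda t_\lambda(g)s_\lambda(\y/\x)$ for $|y_j|<1$. By \eqref{cauchy} with $g$ variables $z_a$, this has degree at most $g$ in each $x_i$.

\begin{lemma}[Exact recipe]\label{exact}
If $g\ge Q$, then $\EE\Phi_f=\mathcal M[G_g]$.
\end{lemma}

\begin{proof}
The argument is in the spirit of \cite{BG}. Let $\Phi_{\z}(\x,\y)$ be the ratio formed from a matrix with generic unitary eigenvalues $z_1^{\pm1},\dots,z_M^{\pm1}$. The Weyl character formula, summed first over the symmetric group, says that
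\[
\spc_\lambda(\z)=\sum_{\bm\eta\in\{\pm1\}^M}\frac{s_\lambda(\z^{-\bm\eta})}{\prod_{a\le b}(1-z_a^{\eta_a}z_b^{\eta_b})}.
\]
Inserting \eqref{cauchy} and comparing factors, we find
\begin{equation}\label{star}
Z(\x,\y)\sum_\lambda\spc_\lambda(\z)s_\lambda(\y/\x)=\Phi_{\z}(\x,\y)\sum_{\bm\eta}Z((\x,\z^{\bm\eta}),\y).
\end{equation}
For empty $\x$ and $M\ge Q$, the left side equals $\Phi_{\z}$; this is the Cauchy identity for $\operatorname{Sp}(2M)$ \cite{Sun}. So $\sum_{\bm\eta}Z(\z^{\bm\eta},\y)=1$ as rational functions whenever $M\ge Q$.

Now take $M=g$ in \eqref{star}, replace $\x$ by $\x^\e$, multiply by $\prod x_i^{g(1-\epsilon_i)}$, and sum over $\e$. By the functional equation, the right side becomes $\Phi_{\z}(\x,\y)\sum_{\e,\bm\eta}Z((\x^\e,\z^{\bm\eta}),\y)$. The last sum is $1$, by the case $M=K+g$ of what we just proved. Extend to all unitary $\z$ by continuity and average over $f$.
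\end{proof}

\begin{proposition}[Stable region]\label{far}
In either case of Theorem~\ref{main}, there is $\omega'>\omega$ such that $\Err\ll q^{-\omega'n}$ on $\Reg(\gamma)$.
\end{proposition}

\begin{proof}
For $K=0$ and $\gamma$ large, this is \eqref{origin}. Otherwise put $\varrho=2^{K+1}q^{-1/68}(1-q^{-\gamma})^{-Q}<q^{-\omega}$. By \eqref{step} and \eqref{cauchy}, $G_{g+1}-G_g\ll\varrho^n$ on the polydisc $|x_i|\le1$, $|y_j|\le q^{-\gamma}$. Hence $G_g=G_\infty+O(\varrho^n)$ there, for some $G_\infty$.

At a generic point near the origin, the degree bound on $G_g$ shows that a summand of $\mathcal M[G_g]$ is $O(\prod_{\epsilon_i=-1}|x_i|^g)$. Letting $g\to\infty$ in Lemma~\ref{exact} and using \eqref{origin}, we get $G_\infty=A$. Also $\Err=\mathcal M[G_g-A]$.

Expand $G_g-A$ in monomials $\x^{\bm a}$, and evaluate $\mathcal M$ at a perturbation. Each factor $Z$ is $O(n^C)$. Each monomial $\prod x_i^{g(1-\epsilon_i)+\epsilon_ia_i}$ is $O(\prod q^{(1/4-\varepsilon/2)\max(0,a_i-2g)})$. The $n^K$ exponents with all $a_i\le2g$ have coefficients $O(\varrho^n)$, by Cauchy's inequality. The remaining coefficients come from $A$ alone, so they are $O(\prod q^{-(1/4-\varepsilon/3)a_i})$. In total, $\Err\ll n^C(\varrho^n+q^{-n/6})\ll n^C\varrho^n$.
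\end{proof}

\section{Large sieve analysis}\label{LS}

Let $\xi=(\xi_P)_P$ be variables with values $\pm1$. A function $F$ of finitely many of them expands as $\sum_r\hat F(r)\xi_r$, where $r$ is monic and square-free and $\xi_r=\prod_{P\mid r}\xi_P$. For complex $z=(z_P)$, write $F[z]=\sum_r\hat F(r)z_r$. Then $F[0]$ is the mean of $F$. For any polynomial $f$, the value $F[\chi_f]$ is the mean of $F$ over the $\xi$ that \emph{extend} $\chi_f$, meaning that $\xi_P=\chi_f(P)$ for $P\nmid f$. In particular, $F\ge0$ implies $F[\chi_f]\ge0$.

The \emph{length} of $F$ is the largest $\deg r$ with $\hat F(r)\ne0$. Let $\nu(r)$ count the prime factors of $r$. The norm $\|F\|=\sum_r|\hat F(r)|2^{\nu(r)}$ is submultiplicative. If $F$ has length at most $D$, then for any polynomial $b$, orthogonality gives
\begin{equation}\label{orth}
\sum_{\deg f<D}F[\chi_{bf}]=\sum_{f\text{ monic},\ \deg f=D}F[\chi_{bf}]=q^DF[0].
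\end{equation}

A \emph{form of degree at most $N$} is a function
\[
U=\sum_{\deg P\le N}\frac{a_{\deg P}\,\xi_P}{|P|^{1/2}}\quad(a_d\in\mathbb R);\qquad\text{put}\quad\sigma^2=\sigma(U)^2=\sum_d\frac{a_d^2}d.
\]
There are at most $q^d/d$ primes of degree $d$. So $e^{tU}[0]\le e^{t^2\sigma^2/2}$ for real $t$, $U^k[0]\le(k\sigma^2)^{k/2}$ for even $k$, and $\|U\|\le4\sigma q^{N/2}$.

Let $\NN_D$ be the set of polynomials of degree less than $D$ that are not constant multiples of squares. For $|w|=1$, define
\[
(w\chi_h)_P=w^{\deg P}\chi_h(P),\qquad\zeta(w)_P=(w^{\deg P}-w^{-\deg P})|P|^{-1/2}.
\]
For $h\in\NN_d$, Weil's bound and the trivial bound give $|\sum_{\deg P=j}\chi_h(P)|\le\min(d,q^{j/2})q^{j/2}/j$. By Cauchy--Schwarz and $\min(d,q^{j/2})^2\le dq^{j/2}$,
\begin{equation}\label{weil}
U[w\chi_h]\ll\sigma\min\bigl(d\sqrt N,\ q^{N/4}\sqrt{d/N}\bigr).
\end{equation}

\begin{lemma}[Powers of forms]\label{power}
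There is an absolute $B\ge1$ such that for $k\ge1$ and $|z_P|\le2$,
\[
|U^k[z]|\le3\sqrt k\,\bigl(|U[z]|+B\sigma\sqrt k\bigr)^k.
\]
\end{lemma}

\begin{proof}
Choose $B$ so that $|\cosh u+z\sinh u|\le\exp(\Re(zu)+B^2|u|^2)$ for all $u\in\mathbb C$ and $|z|\le2$. Multiplying over $P$ gives $|e^{uU}[z]|\le\exp(|uU[z]|+B^2\sigma^2|u|^2)$. This is at most $e^k$ on the circle $|u|=k/(|U[z]|+B\sigma\sqrt k)$. Apply Cauchy's inequality and $k!\le3\sqrt k(k/e)^k$.
\end{proof}

The next two lemmas adapt Heath-Brown's argument \cite{HB}, in which the squares on the two sides of Poisson summation nearly cancel and the dual sum is treated recursively. Below, $\|\cdot\|_2$ is the normalized $L^2$ norm on $|w|=1$.

\begin{lemma}[Poisson summation without squares]\label{poisson}
If $F$ has length at most $R$ and $D\ge1$, then
\begin{multline*}
\Bigl|\sum_{f\in\NN_D}(F[\chi_f]-F[0])\Bigr|\le\|F\|+q^D\sqrt{R+1}\,\bigl\|F[\zeta(w)]-F[0]\bigr\|_2\\
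+\sum_{1\le d\le R-D}q^{(D-d)/2}\max_{|w|=1}\sum_{h\in\NN_d}|F[w\chi_h]|.
\end{multline*}
\end{lemma}

\begin{proof}
Let $r\ne1$ be monic and square-free of degree $\rho$. If $\rho$ is odd, scaling $f$ by a non-square shows that $\sum_{f\in\NN_D}\chi_f(r)=0$. Suppose $\rho$ is even. The series $(1-u)^{-1}\sum_{f\text{ monic}}\chi_f(r)u^{\deg f}$ is the numerator, of degree $\rho-2$, of the zeta function of $y^2=r(t)$. Its functional equation reads
\[
\sum_{\deg f<D}\chi_f(r)=q^{D-\rho/2}\sum_{\deg h<\rho-D}\chi_h(r).
\]
The constant multiples of squares contribute $\sum_{b\mid r}\mu(b)\max(0,q^{\lceil D/2\rceil-\deg b}-1)$ on the left, and similarly on the right. Write $\max(0,X-1)=X-\min(1,X)$. The terms $X$ cancel, because $D-\rho/2+\lceil(\rho-D)/2\rceil=\lceil D/2\rceil$. Thus
\begin{multline*}
\sum_{f\in\NN_D}\chi_f(r)=\sum_{b\mid r}\mu(b)\min(1,q^{\lceil D/2\rceil-\deg b})\\
-q^{D-\rho/2}\sum_{b\mid r}\mu(b)\min(1,q^{\rho/2-\deg b-\lfloor D/2\rfloor})
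+q^{D-\rho/2}\sum_{h\in\NN_{\rho-D}}\chi_h(r).
\end{multline*}
Multiply by $\hat F(r)$ and sum over $r$. The first term gives at most $\|F\|$.

For the second, note that $\zeta(w)_r=q^{-\rho/2}\sum_{b\mid r}\mu(b)w^{\rho-2\deg b}$. So we get $-q^D\sum_{2\mid j}\min(1,q^{j/2-\lfloor D/2\rfloor})c_j$, where $\sum_{|j|\le R}c_jw^j=F[\zeta(w)]-F[0]$. Apply Cauchy--Schwarz.

For the third, put $d=\rho-D$, and note that $\sum_{\deg r=\rho}\hat F(r)\chi_h(r)$ is a Fourier coefficient of $w\mapsto F[w\chi_h]$.
\end{proof}

\begin{lemma}[Large sieve for powers]\label{sieve}
There are $C_1,C_2\ge1$, depending only on $q$, with the following property. Let $N\ge1$ be an integer, $T=q^{N/4}$ and $H=q^{N^3}$. For every form $U$ of degree at most $N$ with $\sigma\le1$, every even $k\ge0$, and every $D\ge1$,
\[
\sum_{f\in\NN_D}U^k[\chi_f]\le k^{k/2}\bigl(C_1^kq^D+H(C_2T)^kq^{D/2}\bigr).
\]
\end{lemma}

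\begin{proof}
If $N<16$, then $U$ is bounded and a large $C_1$ suffices. If $k\le N^2$, extend the sum to all $f$ with $\deg f<\max(D,kN)$ and use \eqref{orth}. Now let $N\ge16$ and $k>N^2$, and induct on $k$. Put $\kappa=2\lceil4k/N\rceil$ and $k'=k-\kappa$. Then
\[
\sqrt k\le\kappa\le k,\qquad 4^k\le T^\kappa\le q^{4k},\qquad k/\sqrt T\le\kappa.
\]

First take $d\le kN/2$ and $|w|=1$. For $h\in\NN_d$, put $t_h=|U[w\chi_h]|/\sqrt k$. By \eqref{weil}, $t_h\le C_0T$ for a constant $C_0\ge B$. For $0\le t\le C_0T$ we claim that
\[
(t+B)^k\le(2B)^k+(eC_0T)^\kappa t^{k'}.
\]
This is clear for $t\le B$. For $B<t\le B\sqrt T$, use $(2t)^k\le2^k(B\sqrt T)^\kappa t^{k'}$ and $2^k\le T^{\kappa/2}$. For $t>B\sqrt T$, use $(1+B/t)^k\le e^\kappa$.

For $u\in\mathbb C$, the number $|u|^{k'}$ is at most $k'+1$ times the mean of $(\Re(e^{i\theta}u))^{k'}$ over $\theta$. The form with coefficients $a_j\Re(e^{i\theta}w^j)$ has $\sigma\le1$. So Jensen's inequality and the induction hypothesis give
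\[
\sum_{h\in\NN_d}t_h^{k'}\le k\bigl(C_1^{k'}q^d+H(C_2T)^{k'}q^{d/2}\bigr).
\]
Combine the last two displays with Lemma~\ref{power} and $q^d\le T^kq^{d/2}$. We get
\begin{equation}\label{short}
\sum_{h\in\NN_d}|U^k[w\chi_h]|\le\vartheta\,k^{k/2}H(C_2T)^kq^{d/2},
\end{equation}
where
\[
\vartheta=3\sqrt k\,\bigl((2B/C_2)^k+k(eC_0C_1q^4/C_2)^k+k(eC_0/C_2)^\kappa\bigr).
\]
Since $\kappa\ge\sqrt k$, we have $\vartheta\le k^{-2}$ if $C_2$ is large in terms of $q$ and $C_1$. This settles $D\le kN/2$.

For $D>kN/2$, apply Lemma~\ref{poisson} to $U^k$ with $R=kN$. Every dual index has $d<kN/2\le k^2$. By \eqref{short}, the dual sum is at most $k^{k/2}H(C_2T)^kq^{D/2}$. Next, $U^k[0]\le k^{k/2}$ and $\|U^k\|\le4^kq^D$. Finally $|U[\zeta(w)]|\le2\sqrt N\le2\sqrt k$, so $|U^k[\zeta(w)]|\le(C\sqrt k)^k$ by Lemma~\ref{power}. These terms total at most $C_1^kk^{k/2}q^D$, for a choice of $C_1$ independent of $C_2$.
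\end{proof}

\section{Upper bounds}\label{UB}

We now prove Theorem~\ref{upper}, keeping its hypotheses throughout the section. From here on, $\EE$ also averages over the $\xi$ extending $\chi_f$. Put
\[
\Sigma=\exp\sum_{d\le n}\frac{h_d^2}{2d}\ge1,\qquad Y(f)=\sum_{P\mid f}|P|^{-1/2}.
\]

We need the standard one-sided approximations to the Poisson kernel $\Pi_r(\theta)=\sum_dr^{|d|}e^{id\theta}$; compare \cite{CC,CCM} and \cite[\S5]{BFK}. For real $N\ge1$ and $r=e^{-s}<1$, Poisson summation gives
\[
\Pi_{r,N}(\theta):=\sum_{|d|<N}(r^{|d|}-r^{2N-|d|})e^{id\theta}
=\sum_{\phi\in\theta+2\pi\mathbb Z}\frac{2s\,|1-r^Ne^{iN\phi}|^2}{s^2+\phi^2}.
\]
Since $\Pi_r(\theta)=\sum_\phi2s/(s^2+\phi^2)$, it follows that
\begin{equation}\label{kernel}
(1+r^N)^{-2}\,\Pi_{r,N}\le\Pi_r\le(1-r^N)^{-2}\,\Pi_{r,N}.
\end{equation}

\begin{lemma}[Pointwise bound]\label{point}
Let $2\le m\le n$ and $N=n/m$. There is a form $V_m$, with coefficients $v_d$ supported on $d<N$ and satisfying
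\begin{equation}\label{vd}
v_d=h_d+O\Bigl(\frac dN\Bigl(1+\Bigl(1-\frac dN\Bigr)\log m\Bigr)\Bigr)\qquad(d<N),
\end{equation}
such that for all $f\in\Pn$ and all $\xi$ extending $\chi_f$,
\[
|\Phi_f|\le(S/\Sigma)\,(Cm)^m\exp\bigl(V_m(\xi)+CY(f)\log m\bigr).
\]
\end{lemma}

\begin{proof}
We have $-\log|1-\rho e^{i\theta}|=\int_0^\rho(\Pi_r(\theta)-1)\frac{dr}{2r}$. So \eqref{kernel} yields
\[
\pm\log|1-\rho e^{i\theta}|\le\pm\frac{\log(1\pm\rho^N)}N\mp\sum_{1\le d<N}c_d^\pm\cos d\theta,
\]
where, with $\alpha=d/N$,
\[
c_d^\pm=\frac1N\int_{N\log(1/\rho)}^\infty\frac{e^{-\alpha u}-e^{-(2-\alpha)u}}{(1\pm e^{-u})^2}\,du.
\]
For $u\ge1$ the integrand is $e^{-\alpha u}+O(e^{-u})$. For $u\le1$ it is $O(1)$ with the upper sign, and $O((1-\alpha)/u)$ with the lower sign.

Put $\lambda=\log\max(1,m/(cn^{1-1/Q}))$, or $\lambda=0$ if $Q=0$. Since $m\le n$,
\begin{equation}\label{range}
e^{Q\lambda}\ll m.
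\end{equation}
In particular $\lambda\ll\log m$. For $\rho=|x_i|$ we have $c_d^+=\rho^d/d+O(1/N)$. For $\rho=|y_j|$ we have $c_d^-=\rho^d/d+O((1+(1-\alpha)\lambda)/N)$ and $-\log(1-\rho^N)\le\lambda+O(1)$. Sum over the eigenvalues of $\Theta_f$, which are closed under conjugation, and over all $K+Q$ factors. This gives
\[
\log|\Phi_f|\le-\sum_{d<N}\frac{v_d}d\tr\Theta_f^d+Qm\lambda+O(m),
\]
with $v_d$ independent of $f$ and as in \eqref{vd}. By the Euler product and the prime polynomial theorem,
\[
-\tr\Theta_f^d=\frac d{q^{d/2}}\sum_{\deg P=d}\xi_P+\bm1_{2\mid d}
+O\Bigl(q^{-d/6}+d\sum_{P\mid f,\ \deg P\in\{d,d/2\}}|P|^{-1/2}\Bigr).
\]
Now use \eqref{range}, $v_d\ll\log m$, and $\sum_{d<N,\,2\mid d}v_d/d=\log(S/\Sigma)+O(\log m)$.
\end{proof}

Fix a large constant $m_0$, and let $m\in[m_0,n]$ be an integer. Let $I_i$ be the set of primes with $2^{-i-1}n\le\deg P<2^{-i}n$. For $2^i\ge m^2$, let $V_{m,i}$ be the part of $V_m$ supported on $I_i$. Then $\sigma(V_{m,i})\ll1$ by \eqref{vd}. Let $V_m^\sharp$ be the rest of $V_m$. Define
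\[
\ell_i=2\lceil2^{3i/4}\rceil,\qquad E_\ell(u)=\sum_{j\le\ell}\frac{u^j}{j!},\qquad W_m=\prod_{2^i\ge m^2}E_{\ell_i}(V_{m,i}).
\]
For even $\ell$ and real $u$, we have $E_\ell(u)>0$ and
\begin{equation}\label{taylor}
|E_\ell(u)-e^u|\le2^{-\ell}e^{2|u|}.
\end{equation}

\begin{lemma}[Weights]\label{weights}
\leavevmode
\begin{enumerate}
\item $W_m$ has length $O(n/\sqrt m)$, hence at most $n/2$, and $\|W_m\|\le\exp(Cn/\sqrt m)$.
\item If the $z_P$ are purely imaginary and $|z_P|\le2|P|^{-1/2}$, then $W_m[z]\ll\Sigma$. The same holds if a factor of $W_m$ is omitted.
\item For $t\ge1$, we have $\EE[W_me^{tY}]\ll\Sigma\,e^{Ct^2}$.
\end{enumerate}
\end{lemma}

\begin{proof}
(1): The length and $\log\|W_m\|$ are both at most $C\sum_{2^i\ge m^2}\ell_i2^{-i}n\ll n/\sqrt m$.

(2): For a function $F$ of the primes in $I_i$, the value $F[z]$ is the mean of $F\prod_{P\in I_i}(1+z_P\xi_P)$. This product has mean square $\prod(1+|z_P|^2)\ll1$. By \eqref{taylor} and Cauchy--Schwarz,
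\[
E_{\ell_i}(V_{m,i})[z]=\prod_{P\in I_i}(\cosh b_P+z_P\sinh b_P)+O(2^{-\ell_i}),\qquad b_P=\frac{v_{\deg P}}{|P|^{1/2}}.
\]
As $z_P$ is imaginary, each factor has modulus at most $\exp(b_P^2/2+C|P|^{-2})$. Hence $W_m[z]\ll\exp\sum_{d<n/m^2}v_d^2/(2d)$, which is $O(\Sigma)$ by \eqref{vd}.

(3): Let $f_0$ be the product of the $\lfloor\nu(f)/2\rfloor$ prime factors of $f$ of least degree. Then $\deg f_0\le n/2$ and $Y(f)\le2Y(f_0)+1$. So
\[
e^{tY(f)}\le e^t\sum_{b\mid f,\ \deg b\le n/2}\ \prod_{P\mid b}(e^{2t/\sqrt{|P|}}-1).
\]
For each square-free $b$, extend the sum over $f$ to all monic multiples of $b$ of degree $n$, and use \eqref{orth}. We get the bound $Ce^tW_m[0]\prod_P(1+(e^{2t/\sqrt{|P|}}-1)/|P|)$. The logarithm of a factor is at most $2t|P|^{-1/2}$, and is $O(t|P|^{-3/2})$ when $|P|>t^2$. These sum to $O(t^2)$.
\end{proof}

\begin{lemma}[Weighted large sieve]\label{twist}
Let $U$ be a form of degree at most $N'$ that involves no $I_i$ with $2^i\ge m^2$. Let $k\in[m,4m]$ be even, with $kN'\le2n(1-1/\log m)$. Then
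\[
\EE[W_mU^k]\ll\Sigma\,(Cm\,\sigma(U)^2)^{k/2}.
\]
\end{lemma}

\begin{proof}
We may assume that $\sigma(U)=1$ and that $N'$ is an integer. Put $D=n+1$. By positivity, the left side is $\ll q^{-D}\sum_{f\in\NN_D}(W_mU^k)[\chi_f]$.

\emph{Case 1: $m\ge n^{3/4}$.} Then $W_m=1$ and $N'^3\ll m$, so Lemma~\ref{sieve} gives the result.

\emph{Case 2: $m<n^{3/4}$.} Write $W_mU^k=U^k[0]\,W_m+F$. The first part contributes $O(k^{k/2}\Sigma)$, by positivity and \eqref{orth}. Since $W_m$ and $U$ involve disjoint primes,
\[
F[z]=W_m[z]\,(U^k[z]-U^k[0]).
\]
Apply Lemma~\ref{poisson} to $F$, with $R=2n-n/\log m$. By Lemma~\ref{weights}(1), Lemma~\ref{power} and \eqref{weil}, its first and third terms are
\[
\ll q^{D-n/(2\log m)}\exp\bigl(Cn/\sqrt m+Cm\log n\bigr)\ll q^D.
\]
For the second term, by Lemma~\ref{weights}(2) it is enough to prove that
\begin{equation}\label{L2}
\|U^k[\zeta(w)]-U^k[0]\|_2\ll n^{-1/2}(Ck)^{k/2}.
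\end{equation}

Let $U_+$ be the form with coefficients $|a_d|$, and let $\zeta_+(w)_P=(w^{\deg P}+w^{-\deg P})|P|^{-1/2}$. A product of $k$ variables that reduces to $\xi_r$ must contain $\xi_P$ for each $P\mid r$. So for any such $P$,
\[
|\widehat{U^k}(r)|\le k\,\widehat{U_+}(P)\,\widehat{U_+^{k-1}}(r/P).
\]
Hence the Fourier coefficients of the function in \eqref{L2} are dominated by those of $k\,U_+[\zeta_+]\cdot U_+^{k-1}[\zeta_+]$. The $a_d$ are supported on $n/(2m^2)\le d\le n$. Therefore
\[
\|U_+[\zeta_+]\|_2^2\le2\sum_d\frac{a_d^2}{d^2}\le\frac{4m^2}n,\qquad
|U_+[\zeta_+]|\le2\sum_d\frac{|a_d|}d\ll\sqrt{\log m}.
\]
By Lemma~\ref{power}, $|U_+^{k-1}[\zeta_+]|\le(Ck)^{k/2}$ for all $w$, and \eqref{L2} follows.
\end{proof}

Call $m$ \emph{good} for $\xi$ if $V_m^\sharp\le m$ and $|V_{m,i}|\le\ell_i/10$ for all $2^i\ge m^2$. In that case \eqref{taylor} gives
\begin{equation}\label{good}
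e^{V_m}\ll e^mW_m.
\end{equation}
Since $V_n=0$, the value $m=n$ is always good.

\begin{lemma}[Bad levels]\label{bad}
For $m_0<m\le n$, let $\mathscr B_m$ be the event that $m-1$ is not good. Then
\[
\EE[W_m\bm1_{\mathscr B_m}]\ll\Sigma\,\Bigl(\frac C{m(\log m)^{1/4}}\Bigr)^m.
\]
\end{lemma}

\begin{proof}
First consider the event $|V_{m-1,i}|>\ell_i/10$, where $2^i\ge(m-1)^2$. With $k=2^{i-1}$, the function $W_mV_{m-1,i}^k$ has length at most $n$. Its mean is $\ll\Sigma(Ck)^{k/2}$, by Cauchy--Schwarz on $I_i$ and Lemma~\ref{weights}(2) on the other primes. By \eqref{orth} and Markov's inequality, the event contributes $\ll\Sigma(Ck/\ell_i^2)^{k/2}\ll\Sigma\exp(-2^i)$. The sum over $i$ is acceptable.

It remains to treat the event $V_{m-1}^\sharp>m-1$. Put $N=n/(m-1)$ and $\tau=(\log m)^{-3/4}$. If $N\le\log_qm$, then $V_{m-1}^\sharp\ll q^{N/2}\log m\le\sqrt m\log m$, and the event is empty. So assume $N>\log_qm$, whence $\tau N\ge1$.

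Write $V_{m-1}^\sharp=U_1+U_2$, where $U_1$ contains the degrees $d>(1-\tau)N$. By \eqref{vd},
\[
\sigma(U_1)^2\ll\tau(\tau\log m)^2=(\log m)^{-1/4},\qquad\sigma(U_2)^2\ll(\log m)^2.
\]
One of $U_1,U_2$ exceeds $m/3$. Lemma~\ref{twist} applies to them with
\[
k_1=2\lfloor m(1-2/\log m)\rfloor,\qquad k_2=2\lfloor m(1+\tau/2)\rfloor,
\]
respectively. So the event contributes
\[
\ll\Sigma\Bigl(\frac C{m(\log m)^{1/4}}\Bigr)^{k_1/2}+\Sigma\Bigl(\frac{C(\log m)^2}m\Bigr)^{k_2/2}.
\]
In the first term, replacing $k_1/2$ by $m$ costs a factor $C^m$. The second term is smaller, because $m^{\tau/2}$ exceeds every fixed power of $\log m$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{upper}]
Apply Lemma~\ref{point} and \eqref{good} with the least good $m\ge m_0$. By Lemma~\ref{weights}(3), the case $m=m_0$ contributes $O(S)$. For $m>m_0$ the event $\mathscr B_m$ occurs. H\"older's inequality with $p=\log m$, followed by Lemmas~\ref{weights}(3) and~\ref{bad}, gives
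\[
\EE[W_me^{CpY}\bm1_{\mathscr B_m}]\le\EE[W_me^{Cp^2Y}]^{1/p}\,\EE[W_m\bm1_{\mathscr B_m}]^{1-1/p}
\ll\Sigma\Bigl(\frac C{m(\log m)^{1/4}}\Bigr)^m.
\]
Therefore $\EE|\Phi_f|\ll S+S\sum_{m>m_0}(C(\log m)^{-1/4})^m\ll S$.
\end{proof}

\section{Ratio asymptotics}\label{proofs}

\subsection{Proof of Theorem~\ref{main}}

For $\beta\ge\gamma$, use Proposition~\ref{far} and $S\gg n^{-C}$. Now let $\beta<\gamma$. Fix $\omega''<\omega'$ and $\theta\in(0,1)$ with $(1-\theta)\omega''>\omega$. For a large fixed integer $J$, consider the bounded holomorphic function
\[
\Psi(z)=\frac{\Err(\x,q^{-z}\y)}{S(\x,\y)\,(1+n(z+\beta))^J},\qquad-(1-\theta)\beta\le\Re z\le\gamma-\beta.
\]
On this strip, $|1+n(z+\beta)|\gg1+n|z|$.

On the left edge, $(\x,q^{-z}\y)$ lies in $\Reg(\theta\beta)$. So $\Psi\ll1$ there, by Theorem~\ref{upper}, Lemma~\ref{size} and \eqref{slow}. On the right edge, $\Psi\ll q^{-\omega''n}$ by Proposition~\ref{far}. The three lines theorem gives $\Psi(0)\ll q^{-\omega''(1-\theta)n\beta/\gamma}$. The surplus in the exponent absorbs $(1+n\beta)^J$, which proves the theorem. \qed

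\subsection{Proof of Corollary~\ref{cor}}

For $(K,Q)=(0,1)$ we have $\MT=1$. For real $s$ we have $h_d=-q^{-d\beta}$, so $h_d^2+h_{2d}=0$ and $S=1$. Apply Theorem~\ref{main}. \qed

\subsection{Proof of Theorem~\ref{false}}

We use a single supersingular curve. Large eigenvalue multiplicities for curves of this kind are classical, and underlie the construction of \cite{TS}.

Let $f=t^n-t\in\Pn$, and note that $n\equiv1\bmod4$. For $a\in\FF_{n^2}\setminus\FF_n$ we have $f(a)^{n-1}=-1$. Hence $f(a)^{(n^2-1)/2}=(-1)^{(n+1)/2}=-1$. Now
\[
\tr\Theta_f^d=-q^{-d/2}\sum_{a\in\FF_{q^d}}\chi(f(a)),
\]
with $\chi$ the quadratic character of $\FF_{q^d}$. So $\tr\Theta_f^{2k}=n-1=2g$, which forces $\Theta_f^{2k}=1$. If $2k\nmid d$, then $\tr\Theta_f^d=\tr\Theta_f^{d'}$ for some $1\le d'\le k$, and so $|\tr\Theta_f^d|\le q^{k/2}=\sqrt n$. Consequently, for real $\beta\ge n^{-2}$,
\[
-\log L(\tfrac12+\beta,\chi_f)=\sum_{d\ge1}\frac{\tr\Theta_f^d}{dq^{d\beta}}
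=\frac{n-1}{2k}\log\frac1{1-n^{-2\beta}}+O(\sqrt n\log n).
\]
In particular, $\log L(\frac58,\chi_f)\ll n^{3/4}$.

Let $Q\ge2$, and put all denominators at $\frac12+\beta$, where $n^{-2}\le\beta\le n^{-2/Q}/(4\log n)$. Then $1-n^{-2\beta}\le\frac12n^{-2/Q}$. Since $n^{1/k}=q$,
\[
\Phi_f\ge q^{n-1}\,2^{Q(n-1)/(2k)}\exp(-Cn^{3/4}).
\]
Every other term of the average is positive, since the $L$-functions are positive for real $s>\frac12$. Thus
\begin{equation}\label{big}
\EE\Phi_f\ge2^{n/(2k)}.
\end{equation}
Together with Lemma~\ref{size}, this proves (1).

For (2), let $Q=2$ and $\beta_1=1/(4n\log n)$. Let $M(\beta)$ and $M^*(\beta)$ be the maxima of $|\EE\Phi_f|$ and $|\Err|$ over $|y_1|,|y_2|\le q^{-\beta}$. By Cauchy--Schwarz,
\[
M(\beta)=\max_{|y|=q^{-\beta}}\EE\bigl[L(\tfrac58,\chi_f)^K|\Lambda_f(y)|^{-2}\bigr].
\]
Take $N=k$ in \eqref{kernel}, and use $|\tr\Theta_f^d|\le q^{d/2}$ for $d\ge1$. For every $f\in\Pn$, every real $\phi$, and $r=e^{-s}$ with $s\le1/k$, we get $\sum_\theta\Pi_r(\theta+\phi)\ll n/(ks)$, where $\theta$ runs over the eigenangles of $\Theta_f$. Integrating over a dyadic range of $s$ gives $M(\beta_1/2)\le e^{Cn/k}M(\beta_1)$.

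By \eqref{big} and Lemma~\ref{size}, the same inequality holds for $M^*$, and $M^*(\beta_1)\ge1$. By the three circles theorem, $\log M^*$ is convex in $\beta$. So for $\beta\ge\beta_1$,
\[
\log M^*(\beta)\ge-\frac{Cn/k}{\beta_1/2}\,(\beta-\beta_1)\ge-C\beta n^2.
\]
This proves (2). \qed

\subsection{Proof of Theorem~\ref{trim}}

Let $\alpha>0$ be a small constant, $J=\lfloor\alpha n\rfloor$, and $\eta=\alpha/(4Q)$. By Cauchy's formula, $\max_{|y|\le q^{-\beta/2}}|\Lambda_f(y)|^{-1}$ is $O(n)$ times the mean of $|\Lambda_f|^{-1}$ on $|y|=q^{-1/(4n)}$. Theorem~\ref{upper} for $(K,Q)=(0,1)$ and Markov's inequality give the bound on $|\mathscr E|$.

For a holomorphic function $G$ of $\y$, let $G^\le$ be its Taylor polynomial of total degree $J$. If $|G|\le M$ on the polydisc of radius $q^{-\beta/2}$, then $G-G^\le\ll nMq^{-\beta J/2}$ on that of radius $q^{-\beta}$. Write $\Phi_f=X_fG_f$, where $X_f$ is the numerator. By Theorem~\ref{upper}, $\EE|X_f|^4\ll n^C$. Using the definition of $\mathscr E$ and Lemma~\ref{size}, we get
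\[
\EE[|\Phi_f-\Phi_f^\le|\bm1_{f\notin\mathscr E}]\ll n^Cq^{-\alpha\beta n/4},\qquad\MT-\MT^\le\ll n^Cq^{-\alpha\beta n/2}.
\]
By Proposition~\ref{far} and Cauchy's inequality, $\EE\Phi_f^\le-\MT^\le\ll q^{\gamma J-\omega n}$, which is acceptable for small $\alpha$.

It remains to bound $\EE[|\Phi_f^\le|\bm1_{\mathscr E}]$. The mean $\EE|G_f^\le|^2$ is at most the sum of the moduli of $O(n^C)$ Taylor coefficients, of degree at most $2J$, of the ratio average with no numerators and $2Q$ denominators. For that average, these coefficients of $\MT$ are $O(n^C)$ by Lemma~\ref{size}. Those of $\Err$ are $O(1)$ by \eqref{origin}, if $\alpha$ is small. Hence
\[
\EE[|\Phi_f^\le|\bm1_{\mathscr E}]\le(\EE|X_f|^4)^{1/4}(\EE|G_f^\le|^2)^{1/2}(|\mathscr E|/|\Pn|)^{1/4}\ll n^Cq^{-\eta\beta n/4}.
\]
Adding the four errors proves the theorem. \qed

\begin{thebibliography}{MPPRW}

\bibitem[AK14]{AK} J.~C. Andrade and J.~P. Keating, \emph{Conjectures for the integral moments and ratios of $L$-functions over function fields}, J. Number Theory \textbf{142} (2014).

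\bibitem[BDPW]{BDPW} J.~Bergstr\"om, A.~Diaconu, D.~Petersen, and C.~Westerland, \emph{Hyperelliptic curves, the scanning map, and moments of families of quadratic $L$-functions}, arXiv:2302.07664.

\bibitem[BFH26]{BFH} H.~M. Bui, A.~Florea, and A.~Heycock, \emph{Small values of the Riemann zeta-function near the critical line}, arXiv:2610.27591.

\bibitem[BFK21]{BFK} H.~M. Bui, A.~Florea, and J.~P. Keating, \emph{The Ratios Conjecture and upper bounds for negative moments of $L$-functions over function fields}, arXiv:2109.10396.

\bibitem[BG06]{BG} D.~Bump and A.~Gamburd, \emph{On the averages of characteristic polynomials from classical groups}, Comm. Math. Phys. \textbf{265} (2006).

\bibitem[CC11]{CC} E.~Carneiro and V.~Chandee, \emph{Bounding $\zeta(s)$ in the critical strip}, J. Number Theory \textbf{131} (2011).

\bibitem[CCM19]{CCM} E.~Carneiro, A.~Chirre, and M.~B. Milinovich, \emph{Bandlimited approximations and estimates for the Riemann zeta-function}, Publ. Mat. \textbf{63} (2019).

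\bibitem[CFZ08]{CFZ} J.~B. Conrey, D.~W. Farmer, and M.~R. Zirnbauer, \emph{Autocorrelation of ratios of $L$-functions}, Commun. Number Theory Phys. \textbf{2} (2008).

\bibitem[Flo21]{Flo} A.~Florea, \emph{Negative moments of $L$-functions with small shifts over function fields}, arXiv:2111.10477.

\bibitem[Har13]{Har} A.~J. Harper, \emph{Sharp conditional bounds for moments of the Riemann zeta function}, arXiv:1305.4618.

\bibitem[HB95]{HB} D.~R. Heath-Brown, \emph{A mean value estimate for real character sums}, Acta Arith. \textbf{72} (1995).

\bibitem[MPPRW]{MPPRW} J.~Miller, P.~Patzt, D.~Petersen, and O.~Randal-Williams, \emph{Uniform twisted homological stability}, arXiv:2402.00354.

\bibitem[RS15]{RS} M.~Radziwi\l\l{} and K.~Soundararajan, \emph{Moments and distribution of central $L$-values of quadratic twists of elliptic curves}, Invent. Math. \textbf{202} (2015).

\bibitem[Sou09]{Sou} K.~Soundararajan, \emph{Moments of the Riemann zeta function}, Ann. of Math. \textbf{170} (2009).

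\bibitem[Sun90]{Sun} S.~Sundaram, \emph{The Cauchy identity for $\operatorname{Sp}(2n)$}, J. Combin. Theory Ser. A \textbf{53} (1990).

\bibitem[TS67]{TS} J.~Tate and I.~R. Shafarevich, \emph{The rank of elliptic curves}, Dokl. Akad. Nauk SSSR \textbf{175} (1967).

\bibitem[Wan24]{Wan} V.~Y. Wang, \emph{Notes on zeta ratio stabilization}, arXiv:2402.01214.

\end{thebibliography}
\end{document}
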